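# STARK–WANNIER OPERATORS WITH PURELY SINGULAR SPECTRUM IN IRRATIONAL FIELDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $H=-d^2/dx^2-Fx+v$, where $v$ is a periodic measure. If $v$ is a comb of $\delta$ functions, or has Fourier coefficients $(\ln n)^{-\beta}$ with $0<\beta<1/2$, the spectrum is shown to be purely singular whenever $\pi^2/F$ is irrational. For an arbitrary $v\notin H^{-1/2}$ the same holds for almost every $F$. We also find the decay rate of the subordinate solutions. For almost every strength of a local perturbation, it yields a transition from pure point to singular continuous spectrum at an explicit field.

## 1. Introduction

The subject of this paper is the operator
$$H=-\frac{d^2}{dx^2}-Fx-\kappa\ln\langle x\rangle+v,\qquad F>0,\quad \kappa\in\mathbb R,\tag{1.1}$$
in $L_2(\mathbb R)$. Here $\langle x\rangle=(1+x^2)^{1/2}$, and $v$ is a real, locally finite, 1-periodic measure. The Stark–Wannier operator proper has $\kappa=0$. Put
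$$\hat v(n)=\int_{(0,1]}e^{-2\pi inx}\,dv,\qquad \Sigma(l)=\sum_{1\le n<l}\frac{|\hat v(n)|^2}{n},\tag{1.2}$$
so that $v\in H^{-1/2}(\mathbb T)$ exactly when $\Sigma$ is bounded.

For regular $v$ the absolutely continuous (a.c.) spectrum fills the line; see [4, 16] and the references there. Perelman [14] proved this under a very weak condition.

**Theorem 1.1** ([14]). *If $v\in L_1(\mathbb T)\cap H^{-1/2}(\mathbb T)$, then $\mathbb R$ is an essential support of the a.c. spectrum of $H$.*

Outside $H^{-1/2}$, the potentials that have been studied satisfy
$$\hat v(n)=v_0(\ln n)^{-\beta}\ \text{ for large }n,\qquad v_0\ne0,\quad 0\le\beta<\tfrac12 .\tag{1.3}$$
The case $\beta=0$ includes the Kronig–Penney comb $v=v_0\sum_n\delta(x-n)$. For $\beta>0$ and rational $\pi^2/F$, Perelman [15] showed that the spectrum is purely singular continuous if $\kappa\neq0$, while the a.c. spectrum is $\mathbb R$ if $\kappa=0$. Frank and Larson [7] obtained the latter conclusion for the comb, as predicted by Buslaev [2], and left irrational fields open. For non-resonant fields Ao [1] had predicted a transition from point to continuous spectrum. A transition at $F=v_0^2/2$ is proved in [7] for a random comb, with independent centred couplings of variance $v_0^2$.

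We show that singular spectrum needs neither the logarithmic term nor randomness.

**Theorem 1.2.** *Let $\kappa=0$ and let $v$ satisfy (1.3). For every $F$ with $\pi^2/F\notin\mathbb Q$, the spectrum of $H$ is $\mathbb R$ and is purely singular.*

**Theorem 1.3.** *Let $\kappa\in\mathbb R$ and let $v\notin H^{-1/2}(\mathbb T)$ be arbitrary. For a.e. $F$, the spectrum of $H$ is $\mathbb R$ and is purely singular.*

To describe the singular spectrum, let $\Delta_l$ be the interval on which $Fx+\kappa\ln\langle x\rangle+E$ increases from $\pi^2(l-\frac12)^2$ to $\pi^2(l+\frac12)^2$. Set
$$F_*=\frac12\sum_{0<x\le1}v(\{x\})^2 .$$

**Theorem 1.4.** *Assume one of the following:*

*(a) $v\notin H^{-1/2}(\mathbb T)$, and $F$ lies outside a null set depending on $v$ and $\kappa$;*

*(b) $\kappa=0$, $v$ satisfies (1.3), and $\pi^2/F$ is irrational with irrationality exponent less than 3.*

*Then for a.e. $E$ the equation $H\psi=E\psi$ has a solution $\psi_-$, subordinate at $+\infty$, such that*
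$$\ln\int_{\Delta_l}\psi_-^2\,dx=-\frac{\Sigma(l)}{2F}\,(1+o(1)),\qquad l\to\infty.\tag{1.4}$$
*For a.e. $t\in\mathbb R$, the spectrum of $H+t\mathbf 1_{[0,1]}$ is pure point if $F<F_*$ and purely singular continuous if $F>F_*$.*

**Corollary 1.5.** *Let $\kappa=0$ and $\pi^2/F\notin\mathbb Q$. For a dense $G_\delta$ set of real $v\in L_1(\mathbb T)$, the spectrum of $H$ is $\mathbb R$ and is purely singular continuous.*

*Remarks.*

1. Theorem 1.2 completes [7, 15]. For the potentials treated there and $\kappa=0$, a.c. spectrum is present if and only if $F\in\pi^2\mathbb Q$.

2. The example of [15] shows that Theorem 1.1 is sharp for one family of potentials, countably many fields and $\kappa\ne0$. Theorem 1.3 is a converse to Theorem 1.1 for every potential and almost every field.

3. For the comb, $F_*=v_0^2/2$, the threshold of the random model. For $v\in L_1(\mathbb T)$, $F_*=0$.

4. Theorems 1.2–1.4 do not separate point from singular continuous spectrum at $t=0$, and we do not treat $F=F_*$.

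Following [2, 7, 15], we reduce the eigenvalue equation to a discrete system (Section 2). Up to summable errors, it is the Szegő recursion with coefficients of size $|\hat v(l)|l^{-1/2}$ and a cubic phase. In Section 3 we prove a law of large numbers for this system, of the kind known for random decaying potentials [11]. Independence is replaced by analyticity in the spectral parameter and a fourth moment bound for cubic Weyl sums. The expansion used there is modelled on rough path estimates [13], with the bisection of Christ and Kiselev [3]. The counting argument in Appendix 2 adapts that of Heath-Brown [10]. Section 4 completes the proofs. Classical facts of Fourier analysis used by name can be found in [20].

## 2. Reduction to a discrete system

### 2.1. Preliminaries

**2.1.1. Spectral background.** Let $\phi>0$ be the periodic ground state of $-d^2/dx^2+v$. The substitution $\psi=\phi f$ turns $H$ into a Sturm–Liouville operator with continuous coefficients, so Weyl theory and subordinacy theory apply [19, Ch. 9]. The left half-line operator has discrete spectrum, and for each real $E$ some solution lies in $L_2(-\infty,0)$. We use the following facts [8, 9].

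- The a.c. spectrum of $H$ is that of the right half-line operator. It is empty if a solution subordinate at $+\infty$ exists for a.e. $E$.
- The singular part of the spectral measure is carried by those $E$ for which one solution is subordinate at both ends.

After a shift of $E$ we may assume $\hat v(0)=0$. Constants in this section are uniform for $E$ in compact sets. Functions of bounded variation are right-continuous, so that $d(fg)=f_-\,dg+g\,df$.

**2.1.2. Prüfer variables.** For large $x$ put $p=(Fx+\kappa\ln\langle x\rangle+E)^{1/2}$, and let $\xi'=p$. The inverse function $X(k)$ of $p$ satisfies
$$X'(k)=\frac{2k}{F}(1+\varrho(k)),\tag{2.1}$$
where $\varrho$ and its derivatives are $O(k^{-2})$. Put $x_l=X(\pi l-\frac\pi2)$ and $X_l=X(\pi l)$. Then $\Delta_l=(x_l,x_{l+1}]$ has length $\asymp l$, and $\xi''\asymp 1/l$ on it.

For a real solution $\psi$ of $H\psi=E\psi$, let $Q=p^{1/2}\psi$ and $w=e^{-i\xi}(Q-iQ'/p)$. Then $\psi=p^{-1/2}\operatorname{Re}(we^{i\xi})$ and
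$$dw=-i\,(w_-+\bar w_-e^{-2i\xi})\,(d\mu+O(p^{-5})\,dx),\qquad d\mu=\frac{dv}{2p}.\tag{2.2}$$
For two solutions, $\operatorname{Im}(\bar w_1w_2)$ is their Wronskian up to sign.

**Lemma 2.1.** *Let $\nu$ be $v$ or Lebesgue measure. Let $f(y,k)$ be Borel and 1-periodic in $y$, with $f$ and $\partial_kf$ bounded for $|k-\pi l|\le\pi/2$, uniformly in $l$. For any interval $\Delta\subset\Delta_l$,*
$$\int_\Delta e^{\pm2i\xi}f(x,p(x))\,d\nu=O(l^{1/2}),\tag{2.3}$$
$$\int_\Delta f(x,p(x))\,d\nu=\int_\Delta dx\int_{(0,1]}f(y,p(x))\,d\nu(y)+O(1).\tag{2.4}$$

The proof is in Appendix 1.

Write $w_l=w(x_l)$. Since $|\mu|(\Delta_l)\le C$, Gronwall's inequality bounds $w$ and its variation on $\Delta_l$ by $C|w_l|$. By Lemma 2.1, the primitives of $d\mu$ and $e^{-2i\xi}d\mu$ starting at $x_l$ are $O(l^{-1/2})$. Integration by parts in (2.2) gives
$$w(x)=w_l(1+O(l^{-1/2}))\ \text{ on }\Delta_l,\qquad \int_{\Delta_l}\psi^2dx=\frac\pi F|w_l|^2(1+o(1)).\tag{2.5}$$

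For independent solutions the product of the two numbers $|w_l|$ is bounded below. Hence $+\infty$ is a limit point endpoint.

Fix an even smooth function $\chi$, supported in $(-\pi/2,\pi/2)$ and equal to 1 near 0. Let $f_l=\chi(l^{-1/2}(p-\pi l))\psi$. By (2.5), $|w|\asymp|w_l|$ on the support of $f_l$. Therefore $\|f_l\|^2\asymp l^{1/2}|w_l|^2$ and $\|(H-E)f_l\|^2\le Cl^{-1/2}|w_l|^2$. Thus $\sigma(H)=\mathbb R$ for all $F,\kappa,v$.

### 2.2. The discrete system

**Proposition 2.2.** *There is a real sequence $\tau_l=O(1/l)$, independent of $E$ and $F$, with the following property. Define*
$$\Theta_l=\tfrac23\pi^3l^3-4\pi\kappa\,l\ln l-2\sum_{1\le n<l}\tau_n,\qquad c_l=\frac{\hat v(l)}{\sqrt{2Fl}}\,e^{i\Theta_l/F},$$
$$z=\exp\Big(-\frac{2\pi i}{F}\big(E+\kappa\ln(\pi^2/F)-2\kappa\big)\Big),\qquad M_lu=\frac{u+c_lz^l\bar u}{\sqrt{1-|c_l|^2}} .$$
*For large $l$ there are real-linear maps $w_l\mapsto u_l$, each within $O(1/l)$ of a rotation, such that*
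$$u_{l+1}=(M_l+\mathcal E_l)u_l,\qquad \|\mathcal E_l\|\le Cl^{-5/4}.\tag{2.6}$$

For the comb, a similar system is derived in [7]. We need, in addition, that the phase correction $\tau_l$ does not depend on $E$. The proof takes three steps.

**2.2.1. Non-resonant terms.** Let $V$ be a periodic primitive of $v$, and set
$$Z(x,k)=\sum_n\chi(k-\pi n)\hat v(n)e^{2\pi inx},\qquad Y(x,k)=\sum_n\frac{1-\chi(k-\pi n)}{2i(\pi n-k)}\hat v(n)e^{2\pi inx}.$$
Then $d_xY-2ikY\,dx=dv-Z\,dx$.

For $|k-\pi l|\le\pi/2$, compare $Y$ with
$$\sum_{n\ne l}\frac{\hat v(n)e^{2\pi inx}}{2\pi i(n-l)} .$$
This function is $e^{2\pi ilx}$ times the mean-zero periodic primitive of $e^{-2\pi ilx}v-\hat v(l)$, so it is bounded uniformly in $l$. The difference is a series whose terms, with their $k$-derivatives, are $O((1+|n-l|)^{-2})$. Hence $Y$, $\partial_kY$ and $\partial_k^2Y$ are uniformly bounded.

Put
$$a=\frac{V}{2p},\qquad b=e^{-2i\xi}\frac{Y(x,p)}{2p},\qquad g=e^{-2i\xi}\frac{Z(x,p)}{2p}.$$
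On $\Delta_l$ these functions are $O(1/l)$, and
$$da=d\mu+O(l^{-3})\,dx,\qquad db=e^{-2i\xi}d\mu-g\,dx+r\,dx.\tag{2.7}$$
Here $r=e^{-2i\xi}p'\,\partial_k(Y/2k)|_{k=p}$ has the form $l^{-2}e^{-2i\xi}f(x,p)$, with $f$ as in Lemma 2.1.

**2.2.2. The resonant term.** On $\Delta_l$ define
$$G(x)=\int_{x_l}^xg\quad(x<X_l),\qquad G(x)=-\int_x^{x_{l+1}}g\quad(x\ge X_l),\qquad g_l=\int_{\Delta_l}g .$$
Then $dG=g\,dx-g_l\delta_{X_l}$, and $G$ vanishes near the endpoints of $\Delta_l$.

**Lemma 2.3.** *With $\Phi_l=2(\xi(X_l)-\pi lX_l)$,*
$$g_l=\frac{\hat v(l)}{\sqrt{2Fl}}e^{-i\pi/4-i\Phi_l}+O(l^{-3/2}),\qquad G(X_l-)=\frac{g_l}2+O(l^{-1}),$$
$$|G|\le \frac{C}{l^{1/2}+|x-X_l|},\qquad \int_{\Delta_l}G\bar g\,dx=O(l^{-3/2}).$$

This is also proved in Appendix 1.

We have $\frac d{dk}\big(\xi(X(k))-kX(k)\big)=-X(k)$ and
$$FX(k)=k^2-E-\kappa\ln(k^2/F)+O(k^{-2}\ln k).$$
Integrating, and choosing the additive constant in $\xi$ suitably, we get
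$$-ig_l=\frac{\hat v(l)}{\sqrt{2Fl}}\,z^l\exp\Big(\frac iF\big(\tfrac23\pi^3l^3-4\pi\kappa\,l\ln l\big)\Big)+O(l^{-3/2}\ln l).\tag{2.8}$$

**2.2.3. Passage across $\Delta_l$.** Let $y=w+iaw+i(b+G)\bar w$ and $y_l=y(x_l)$. The value $y_l$ is the same for the two adjacent intervals. The map $w_l\mapsto y_l$ is $I+O(1/l)$ and has determinant $1+O(l^{-2})$. By (2.2) and (2.7),
$$\begin{aligned}dy={}&-ig_l\,\bar w(X_l-)\,\delta_{X_l}+i\bar w r\,dx+a\,(w_-+\bar w_-e^{-2i\xi})\,d\mu\\&-(b+G)(\bar w_-+w_-e^{2i\xi})\,d\mu+O(l^{-3})|w_l|\,dx.\end{aligned}\tag{2.9}$$

Apart from the first term, the coefficients of $w$ and $\bar w$ have total variation $O(l^{-1}\ln l)$ on $\Delta_l$. This has two consequences. First,
$$w(X_l-)=y_l-\tfrac i2g_l\bar y_l+O(l^{-1}\ln l)|y_l|,$$
so the first term contributes $-ig_l\bar y_l+\frac12|g_l|^2y_l+O(l^{-3/2}\ln l)|y_l|$. Second, by (2.5) we may replace $w$ by $y_l$ in the other terms, with an error of the same order.

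The resulting coefficient of $\bar y_l$ is
$$\int(ae^{-2i\xi}-b-G)\,d\mu+i\int r\,dx .$$
By (2.3), all its terms not containing $G$ are $O(l^{-3/2})$. Integration by parts and (2.3) give
$$\int G\,d\mu=-\int ag\,dx+O(l^{-3/2})=O(l^{-3/2}).$$

The coefficient of $y_l$ is $\int(a-be^{2i\xi}-Ge^{2i\xi})\,d\mu$. By (2.7) and Lemma 2.3,
$$\int Ge^{2i\xi}d\mu=\int G\,(d\bar b+\bar g\,dx-\bar r\,dx)=-\int\bar bg\,dx+O(l^{-3/2}).$$
Up to $O(l^{-3/2})$, this coefficient is therefore
$$\int_{\Delta_l}\frac{(V-Y)\,dv+\bar YZ\,dx}{4p^2}.$$
By (2.4) and (2.1), the last integral equals $(\tau_l'+i\tau_l)/F+O(l^{-2})$, where the real numbers $\tau_l',\tau_l=O(1/l)$ are defined by
$$\tau_l'+i\tau_l=\int_{\pi l-\pi/2}^{\pi l+\pi/2}\frac{dk}{2k}\int_{(0,1]}\Big[(V-Y(\cdot,k))\,dv+\bar Y(\cdot,k)Z(\cdot,k)\,dx\Big].$$
They do not depend on $E$ or $F$. We have obtained
$$y_{l+1}=\Big(1+\tfrac12|g_l|^2+\frac{\tau_l'+i\tau_l}{F}\Big)y_l-ig_l\bar y_l+O(l^{-3/2}\ln l)|y_l| .$$

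Since the Wronskian is constant, the map $y_l\mapsto y_{l+1}$ has determinant $1+O(l^{-2})$. This forces $\tau_l'=O(l^{-3/2}\ln l)$. Now put $u_l=y_l\exp(-i\sum_{n<l}\tau_n/F)$ and use (2.8). Proposition 2.2 follows. ∎

## 3. Analysis of the discrete model

We study
$$u_{l+1}=M_lu_l,\qquad |z|=1,\quad l\ge l_0,\tag{3.1}$$
where $l_0$ is so large that $|c_l|\le1/2$. The maps $M_l$ have determinant 1. Let $T(l',l)$ be the transfer map from $l$ to $l'$. We treat two settings together.

(a) $v\notin H^{-1/2}$. The symbol $\mathbf E$ denotes the mean over $z$ and over $1/F$ in a fixed compact subinterval of $(0,\infty)$.

(b) $\kappa=0$, (1.3) holds, and $\gamma=\pi^2/F$ is a fixed irrational number. Here $\mathbf E$ is the mean over $z$.

A pair of integers $N<L$, with $N$ large, is called *admissible* if $\Sigma(L)\le2\Sigma(N)$. In setting (b) we also require one of two conditions: either $\gamma$ has irrationality exponent less than 3, or $q^{3/4}\le N<L\le q^{4/5}$ for the denominator $q$ of some convergent of $\gamma$.

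### 3.1. Growth of solutions

**Proposition 3.1.** *Let $N<L$ be admissible. Let $u$ solve (3.1), with a nonzero initial value independent of $z$ and $F$ at some point $l_1\le N$. Then*
$$\mathbf E\max_{N\le l\le L}\left|\ln\frac{|u_l|}{|u_N|}-\frac{\Sigma(l)-\Sigma(N)}{4F}\right|\le C\,\Sigma(N)^{19/20},$$
*where $C$ does not depend on $N$, $L$ or $u$.*

In the proof we write $\Sigma=\Sigma(N)$. Put $\sigma=\sup_l|\hat v(l)|$ in setting (a), and $\sigma=|\hat v(N)|$ in setting (b). In both cases $\Sigma^{-C}\le\sigma\le C$ and $N\ge e^{c\Sigma}$.

For an interval of integers $J\subset[N,L)$, define
$$m_J=\sum_{l\in J}\frac{|\hat v(l)|^2}l,\qquad \bar m_J=\frac{m_J}{\sigma^2}\le\sum_{l\in J}\frac1l,\qquad S_J=\sum_{l\in J}c_lz^l,$$
$$\Gamma_J(h)=\sum_{l,\,l+h\in J}c_{l+h}\bar c_l,\qquad A_J=\frac{m_J}{4F}+\sum_{h\ge1}\Gamma_J(h)z^h .$$
Note that $\operatorname{Re}A_J=\frac12|S_J|^2$. The cubic phase enters the proof only through the next lemma, which is proved in Appendix 2.

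**Lemma 3.2.** *There is $\eta\in(0,1)$ such that, if $\bar m_J\le2\Sigma^{-4/5}$ and $K\ge1$, then*
$$\mathbf E|S_J|^4\le Cm_J\big(\Sigma^{3/5}\bar m_J+N^{-\eta}\bar m_J^{\,\eta}\big),\tag{3.2}$$
$$\mathbf E\sum_{1\le h\le K}|\Gamma_J(h)|^2\le C\,\Sigma^{3/5}(K/\min J)^\eta.\tag{3.3}$$

**3.1.1. A second order expansion.** Put $\zeta_l=\bar u_l/u_l$. For $J=[m,n)$ define
$$\Lambda_J=\sum_{l\in J}\Big(\ln(1+c_lz^l\zeta_l)-\tfrac12\ln(1-|c_l|^2)\Big),$$
$$\rho_J=\Lambda_J-S_J\zeta_m-A_J+\tfrac12S_J^2\zeta_m^2 .$$
Thus $u_n=u_me^{\Lambda_J}$.

To an interval $I$ we attach a tree of subintervals with root $I$. A node $J$ with more than one point is split into a single point and the parts to its left and right. The point is chosen so that each of these two parts has mass $m$ at most $m_J/2$; empty parts are discarded. Nodes of the same depth $d$ are disjoint and have $m_J\le2^{1-d}m_I$. Fix $1<\lambda<2^{\eta/2}$ and put
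$$W_I=\sum_{J}\lambda^{d(J)}|A_J|^{3/2},$$
where the sum runs over all nodes.

**Lemma 3.3.** *We have $|\rho_I|\le CW_I$. Moreover, $|\Lambda_J|\le C(1+W_I)$ for every initial segment $J$ of $I$.*

*Proof.* Let $J=J_1\cup J_2$, with $J_1$ immediately preceding $J_2$. Let $\zeta,\zeta'$ be the values of $\zeta_l$ at their left endpoints. Since $A_J=A_1+A_2+S_2\bar S_1$,
$$\rho_J-\rho_1-\rho_2=S_2D-\tfrac12S_2^2(\zeta'^2-\zeta^2),\qquad D=\zeta'-\zeta-\bar S_1+S_1\zeta^2 .$$
We have $\zeta'=\zeta e^{-2i\operatorname{Im}\Lambda_1}$ and $\bar S_1-S_1\zeta^2=-2i\zeta\operatorname{Im}(S_1\zeta)$. Together with $|S_1|^2\le2|A_1|$, this gives
$$|D|\le2|\Lambda_1-S_1\zeta|+2|S_1|^2\le2|\rho_1|+8|A_1| .$$
Also $|D|\le2+2|S_1|\le 3+2|A_1|$, and $|\zeta'-\zeta|\le\min(2,\,2|S_1|+|D|)$. Hence
$$|D|\le C(|A_1|+|\rho_1|^{2/3}),\qquad|\zeta'-\zeta|\le C(|A_1|^{1/2}+|\rho_1|^{1/3}).$$
By Young's inequality,
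$$|\rho_J|\le\lambda^{1/2}(|\rho_1|+|\rho_2|)+C(|A_1|^{3/2}+|A_2|^{3/2}).$$

Apply this twice, using $|A_{J_1\cup J_2}|\le2|A_1|+2|A_2|$. For a node $J$ with children $J_i$ we obtain
$$|\rho_J|\le\lambda\sum_i|\rho_{J_i}|+C\sum_i|A_{J_i}|^{3/2}.$$
For a single point, $|\rho_J|\le C|A_J|^{3/2}$ by Taylor's formula. Iteration gives $|\rho_J|\le C\lambda^{-d(J)}W_I$ for every node. In particular $|\rho_I|\le CW_I$.

Since $|A_J|^{3/2}\le\lambda^{-d(J)}W_I$, every node satisfies $|\Lambda_J|\le C\lambda^{-d(J)/3}(1+W_I)$. An initial segment is a disjoint union of nodes, at most two of each depth. This proves the second claim. ∎

The polynomial $A_J$ is analytic in $z$ and real at $z=0$. By the theorem of M. Riesz and the Cauchy–Schwarz inequality,
$$\mathbf E|A_J|^{3/2}\le C\,\mathbf E|S_J|^3\le Cm_J^{1/2}(\mathbf E|S_J|^4)^{1/2}.$$
Suppose $\bar m_I\le2\Sigma^{-4/5}$. Summing over the tree and using (3.2), we get
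$$\mathbf EW_I\le Cm_I\sum_{d\ge0}\lambda^d\big(\Sigma^{-1/10}2^{-d/2}+N^{-\eta/2}2^{-d\eta/2}\big)\le Cm_I\Sigma^{-1/10}.\tag{3.4}$$

**3.1.2. Summation over blocks.** Split $[N,L)$ into consecutive blocks $I_j=[N_j,N_{j+1})$, $1\le j\le n$, with
$$\Sigma^{-4/5}\le\bar m_{I_j}\le2\Sigma^{-4/5};$$
the last block may be smaller. This is possible because each point contributes at most $1/N$ to $\bar m$. Note that $n\le\Sigma^{C}$.

By Lemma 3.3, the maximum in Proposition 3.1 is at most
$$C\Big(1+\sum_jW_{I_j}\Big)+\max_k\Big|\sum_{j\le k}U_j\Big|,\tag{3.5}$$
where
$$U_j=\tilde S_jB_j+\sum_{h\ge1}\Gamma_{I_j}(h)z^h-\tfrac12\tilde S_j^2B_j^2,\qquad \tilde S_j=z^{-N_j}S_{I_j},\quad B_j=z^{N_j}\zeta_{N_j}.$$
By (3.4), the first term of (3.5) has mean $O(\Sigma^{9/10})$.

For the second term, observe that $B=z^l\zeta_l$ evolves by $B\mapsto z(B+\bar c_l)/(1+c_lB)$. So $B_j$ is a Blaschke product of degree $N_j$, and therefore
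$$\sum_{k\ge0}k|\hat B_j(k)|^2=N_j .$$
Let $R=\Sigma^A$, with $A$ a large constant; then $R\le N$. Let $B_j'$ be the Fejér mean of $B_j$ of order $[RN_j]$. It satisfies $|B'_j|\le1$ and $\|B_j-B_j'\|_2\le CR^{-1/2}$.

Define $U_j'$ by replacing $B_j$ with $B_j'$ in $U_j$. By (3.2), $\mathbf E|S_{I_j}|^4\le Cm_{I_j}$. Hence
$$\mathbf E|U_j-U_j'|\le CR^{-1/2},\qquad \mathbf E|U_j'|^2\le Cm_{I_j}.$$

Let $U_j''$ be the polynomial $U_j'$ with its terms of degree at most $N_j/R$ removed. Because $B_j'$ is analytic, the removed terms of $\tilde S_jB'_j$ and $(\tilde S_jB_j')^2$ involve only the $c_l$ with
$$l\in J=I_j\cap[N_j,\,N_j+N_j/R].$$
Here $\bar m_J\le2/R$, so $\mathbf E|S_J|^2+\mathbf E|S_J|^4\le C/R$. Together with (3.3), this gives
$$\mathbf E|U_j'-U_j''|^2\le C\Sigma^{3/5}R^{-\eta}.$$
For $A$ large enough we conclude that $\sum_j\mathbf E|U_j-U_j''|\le C$.

The frequencies of $U_j''$ lie in $(N_j/R,\,4RN_{j+1}]$. If a frequency $k$ lies in this interval, then $I_j$ meets $[k/4R-1,\,kR]$. Since $\bar m_J\le\sum_J1/l$, this happens for at most $C\Sigma^{4/5}\ln\Sigma$ values of $j$. So, for any set of indices,
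$$\Big\|\sum U_j''\Big\|_2^2\le C\Sigma^{4/5}\ln\Sigma\,\sum\|U_j''\|_2^2 .$$
The dyadic argument of Rademacher and Menshov now gives
$$\mathbf E\max_k\Big|\sum_{j\le k}U_j''\Big|^2\le C\ln^2(2n)\,\Sigma^{4/5}\ln\Sigma\sum_jm_{I_j}\le C\Sigma^{9/5}\ln^3\Sigma .$$
This proves Proposition 3.1. ∎

### 3.2. Decaying solutions

Put $\ell(l)=\Sigma(l)/4F$.

**Proposition 3.4.** *Consider setting (a), or setting (b) with irrationality exponent less than 3. For almost all values of the averaged parameters, (3.1) has solutions $u^\pm$ with*
$$\operatorname{Im}(\bar u_l^+u_l^-)=1,\qquad \ln|u^\pm_l|=\pm\ell(l)(1+o(1)).$$

*Proof.* Let $L_n$ be the first $l$ with $\Sigma(l)\ge n^{40}$. For large $n$ the pair $L_n<L_{n+1}$ is admissible. Apply Proposition 3.1 to three solutions: the solution $u^+$ with $u^+_{l_0}=1$, and the two solutions equal to $1$ and $i$ at $L_n$. Let $\mathcal D_n$ be the sum of the three maxima.

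Then $\mathbf E\mathcal D_n\le Cn^{38}$, so $\sum n^{-40}\mathcal D_n<\infty$ almost everywhere. By Kronecker's lemma, $\sum_{k\le n}\mathcal D_k=o(n^{40})$. This gives the asymptotics of $u^+$, and also
$$\ln\|T(l,L_n)\|=o(\ell(l)),\qquad L_n\le l\le L_{n+1}.$$

The decaying solution is obtained as in [11, 12]. Take a solution $u$ with $\operatorname{Im}(\bar u^+_lu_l)=1$, and write $u_l=(t_l+i|u_l^+|^{-2})u_l^+$ with $t_l$ real. For $L_n\le l\le L_{n+1}$,
$$|u_l-t_{L_n}u_l^+|=|u^+_{L_n}|^{-2}\,|T(l,L_n)(iu^+_{L_n})|\le e^{-\ell(l)(1+o(1))}.$$
At $l=L_{n+1}$ this yields $|t_{L_{n+1}}-t_{L_n}|\le e^{-2\ell(L_n)(1+o(1))}$. So $t_{L_n}$ has a limit $t_\infty$, and $|t_\infty-t_{L_n}|$ obeys the same bound.

The solution $u^-=u-t_\infty u^+$ then satisfies the required upper bound. The lower bound follows from $|u_l^+||u_l^-|\ge1$. ∎

## 4. End of the proofs

### 4.1. Theorems 1.3 and 1.4

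By Fubini's theorem, in either case of Theorem 1.4 the conclusion of Proposition 3.4 holds for all $E$ outside a Borel null set $\mathcal N$. Fix $E\notin\mathcal N$. Since $\ell(l)\le C\ln l$, we have $|u_l^\pm|=e^{\pm\ell(l)}l^{o(1)}$. Consequently, for $j\ge l$,
$$\|T(l,j+1)\|\le|u_l^+||u^-_{j+1}|+|u_l^-||u^+_{j+1}|\le Ce^{\ell(j)-\ell(l)}j^{1/20}.$$

Consider the equation
$$u_l=u_l^--\sum_{j\ge l}T(l,j+1)\mathcal E_ju_j,\qquad l\ge l_1 .$$
For large $l_1$ it is solved by contraction in the norm $\sup_l|u_l|e^{\ell(l)}l^{-1/10}$. The solution satisfies (2.6), and
$$u_l=u_l^-+O(l^{-1/10}e^{-\ell(l)})=u_l^-(1+o(1)).$$

By (2.5), the corresponding solution $\psi_-$ satisfies (1.4). For any independent solution $\psi$, constancy of the Wronskian gives $\int_{\Delta_l}\psi^2\to\infty$. Hence $\psi_-$ is subordinate and $H$ has no a.c. spectrum. This proves Theorem 1.3 and the first part of Theorem 1.4.

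The operators $H_t=H+t\mathbf 1_{[0,1]}$ have the same eigenvalue equation for $x>1$, so their spectrum is also purely singular. We use spectral averaging [5]: if $P$ is an orthogonal projection, $f\in\operatorname{Ran}P$ and $\mathcal N$ is a null set, then $\mathbf 1_{\mathcal N}(H+tP)f=0$ for a.e. $t$.

Take $P=\mathbf 1_{[0,1]}$. No nontrivial solution vanishes on $(0,1)$, so by the eigenfunction expansion the subspace $L_2(0,1)$ is cyclic for $H_t$. Hence $\mathbf 1_{\mathcal N}(H_t)=0$ for a.e. $t$. Fix such a $t$.

By Wiener's lemma, $\Sigma(l)/\ln l\to2F_*$. Thus, for $E\notin\mathcal N$,
$$\int_{\Delta_l}\psi_-^2\,dx=l^{-F_*/F+o(1)}.$$
If $F>F_*$, no nontrivial solution is square integrable at $+\infty$, so $H_t$ has no eigenvalues. If $F<F_*$, a solution subordinate at both ends is square integrable. The spectral measure is then carried by the eigenvalues. Theorem 1.4 is proved. ∎

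### 4.2. Theorem 1.2

Let $\tilde T(L,N)$ be the transfer map of (2.6). Let $q$ run through the denominators of the convergents of $\gamma$, and put
$$N=\lceil q^{3/4}\rceil,\qquad L=[N^{1+\varepsilon}],$$
with $\varepsilon>0$ small and fixed. For large $q$ this pair is admissible, and
$$c\,\Sigma(N)\le\Sigma(L)-\Sigma(N)\le C\varepsilon\ln N .$$

Apply Proposition 3.1 with $u_N=1$ and $u_N=i$. Outside a set of $z$ of measure $O(\Sigma(N)^{-1/20})$,
$$\|T(L,N)\|\ge e^{c\Sigma(N)},\qquad \max_{N\le l\le L}\|T(l,N)\|\le N^{1/20},$$
provided $\varepsilon$ is small enough. For such $z$,
$$\sum_{N\le l<L}\|T(l+1,N)^{-1}\mathcal E_lT(l,N)\|=O(N^{-3/20}),$$
and so $\tilde T(L,N)=T(L,N)(I+o(1))$. Therefore
$$\|\tilde T(L,N)\|\to\infty\quad\text{in measure on every bounded interval of energies.}\tag{4.1}$$

We finish with the argument of Last and Simon [12]. Let $\psi_1,\psi_2$ be the solutions satisfying the Dirichlet and Neumann conditions at 0, normalized independently of $E$. Let $\rho_1,\rho_2$ be the corresponding spectral measures of the right half-line. Their a.c. parts are equivalent.

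Fix $E_0$ and put $\mathcal I=[E_0-F/4,\,E_0+F/4]$. Let $f=\mathbf 1_{\Delta_l}p_0^{-1/2}e^{-i\xi_0}$, where $\Delta_l,p_0,\xi_0$ are taken at $E_0$. Then $\|f\|\le C$. For $E\in\mathcal I$, the endpoints of $\Delta_l$ move by $O(1)$, so (2.5) gives
$$\int f\psi_i\,dx=\frac{w_l(\psi_i)}2\Big(\int_{\Delta_l}(pp_0)^{-1/2}e^{i(\xi-\xi_0)}dx+o(1)\Big).$$
The phase $\xi-\xi_0$ varies by at most $\pi/4+o(1)$ on $\Delta_l$. Hence $|\int f\psi_i|\ge c|u_l(\psi_i)|$, and Parseval's identity gives
$$\int_{\mathcal I}|u_l(\psi_i)|^2d\rho_i\le C\quad\text{uniformly in large } l .$$

Put $R_l=|u_l(\psi_1)|+|u_l(\psi_2)|$. Constancy of the Wronskian implies $\|\tilde T(L,N)\|\le CR_LR_N$. By the Cauchy–Schwarz inequality,
$$\int_{\mathcal I}\|\tilde T(L,N)\|\min(\rho_1',\rho_2')\,dE\le C .$$
In view of (4.1), $\min(\rho_1',\rho_2')=0$ a.e. on $\mathcal I$. Since $E_0$ is arbitrary, the a.c. spectrum is empty. ∎

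### 4.3. Corollary 1.5

Simon [18] proved the following. Consider a complete metric space of self-adjoint operators in which convergence implies strong resolvent convergence. Then the operators without eigenvalues form a $G_\delta$ set, and so do the operators without a.c. spectrum.

This applies to real $v\in L_1(\mathbb T)$. Indeed, solutions depend continuously on $v$. Both endpoints are limit point, so the Weyl functions and the Green function are continuous in $v$ as well.

If $v$ is a trigonometric polynomial, then $c_l=0$ for large $l$. By (2.6), $|u_l|$ has a positive limit for every nontrivial solution, so there are no eigenvalues. Such $v$ are dense.

The series $\sum_{n\ge2}(\ln n)^{-1/4}\cos2\pi nx$ has convex coefficients and therefore belongs to $L_1(\mathbb T)$. Adding a small multiple of it to a trigonometric polynomial gives (1.3). By Theorem 1.2, the potentials without a.c. spectrum are dense too. Baire's theorem completes the proof. ∎

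## Appendix 1

*Proof of Lemma 2.1.* Write $x=n+y$ with $y\in(0,1]$, and sum over $n$ before integrating in $y$. For fixed $y$, the function $x\mapsto f(y,p(x))$ has bounded variation on $\Delta_l$. Comparing the sum with an integral gives (2.4).

Since $\xi''\asymp1/l$ and $|\Delta_l|\asymp l$, van der Corput's second derivative test bounds the partial sums of $e^{\pm2i\xi(n+y)}$ by $Cl^{1/2}$. Abel summation gives (2.3). ∎

*Proof of Lemma 2.3.* Use the variable $s=p-\pi l$ and put $\omega=2\pi l/F$. By (2.1), the derivative of $2(\xi-\pi lx)$ in $s$ is $2\omega s$ plus a function that is bounded together with its derivatives. Hence
$$g\,dx=\beta_l\,\varphi(s)e^{-i\omega s^2}ds,\qquad\beta_l=F^{-1}\hat v(l)e^{-i\Phi_l}.$$
Here $\varphi$ is supported in $(-\pi/2,\pi/2)$ and bounded in $C^2$, and
$$\varphi(0)=1+O(l^{-2}),\qquad|\varphi|^2=\chi^2+O(l^{-2}).$$

Let $h(s)=(l^{1/2}+l|s|)^{-1}$. For $s\ge0$ the Fresnel integrals
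$$\mathcal F_1(s)=\int_s^\infty e^{-i\omega t^2}dt,\qquad\mathcal F_2(s)=\int_s^\infty\mathcal F_1(t)\,dt$$
are $O(h)$ and $O(h^2)$ respectively, and $\mathcal F_1(0)=\frac12(\pi/\omega)^{1/2}e^{-i\pi/4}$. Two integrations by parts give
$$\int_s^\infty\varphi(\pm t)e^{-i\omega t^2}dt=\varphi(\pm s)\mathcal F_1(s)\pm\varphi'(\pm s)\mathcal F_2(s)+O(h(s)/l).$$

Adding the two identities at $s=0$ gives the formula for $g_l$. For $0<|s|\le\pi/2$ they also give
$$G=-\operatorname{sgn}(s)\,\beta_l\,\varphi(s)\mathcal F_1(|s|)+O(h^2).$$
This implies the bound on $G$ and the value of $G(X_l-)$. Finally,
$$\int G\bar g\,dx=-|\beta_l|^2\int\operatorname{sgn}(s)|\varphi(s)|^2\mathcal F_1(|s|)e^{i\omega s^2}ds+O(l^{-3/2}).$$
The last integral is $O(l^{-2})$, because $\chi$ is even. ∎

## Appendix 2

We prove Lemma 3.2. Put $N'=\min J$. The mean of $|S_J|^4$ over $z$ equals
$$(m_J/2F)^2+2\sum_{h\ge1}|\Gamma_J(h)|^2,$$
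so only the sums $\Gamma_J(h)$ have to be estimated.

**Setting (a).** The second differences of $\Theta_l$ tend to $+\infty$. So for each $h\ge1$ the numbers $\Theta_{l+h}-\Theta_l$, $l\ge N$, are separated by at least 1. Ingham's inequality in the variable $1/F$ gives
$$\mathbf E|\Gamma_J(h)|^2\le C\sum_{l,\,l+h\in J}m_{\{l\}}m_{\{l+h\}} .$$
The sum over $h\le K$ is at most $Cm_J\min(m_J,K/N')$. This implies (3.2) and (3.3).

**Setting (b).** On $[N,L)$ we have $|\hat v(l)|\asymp\sigma$ and $\sigma^2\ln l\asymp\Sigma$. Thus $P=|J|$ satisfies $P\le N'$ and $\bar m_J\asymp P/N'$. Moreover $c_l=b_le^{2\pi i\gamma l^3/3}$, where
$$|b_l|\le C\sigma l^{-1/2},\qquad|b_{l+1}-b_l|\le C\sigma l^{-3/2}.$$

We use two published estimates. Below, $d(m)$ is the divisor function and $\|\cdot\|$ is the distance to $\mathbb Z$.

- (Hardy–Littlewood; see [6, Theorem 6].) If $(a,k)=1$ and $|\alpha-a/k|\le k^{-2}$, then for all real $\theta$,
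$$\Big|\sum_{l=1}^Pe^{2\pi i(\alpha l^2+\theta l)}\Big|\le C(Pk^{-1/2}+k^{1/2}).$$
- (Shiu [17].) If $(r,k)=1$, $x\geq 2$, $x^\varepsilon\le y\le x$ and $k\le y^{1-\varepsilon}$, then
$$\sum_{\substack{x-y<m\le x\\ m\equiv r\ (\mathrm{mod}\ k)}}d(m)\le C_\varepsilon\,\frac yk\ln x .$$

For $1\le h\le P$, let $k\le P<k'$ be consecutive convergent denominators of $h\gamma$. Put
$$n(h)=\min(P/k,\ k'/P)\in[1,P].$$
The phase of $c_{l+h}\bar c_l$ is quadratic in $l$, with leading coefficient $h\gamma$. The first estimate, applied with both $k$ and $k'$, and Abel summation give
$$|\Gamma_J(h)|^2\le C\sigma^4N'^{-2}P\,n(h).\tag{A.1}$$

**Lemma A.1.** *Let $q$ be the denominator of a convergent of $\gamma$. Then*
$$\sum_{h\le P}n(h)\le C_\varepsilon P^\varepsilon(P+P^2/q+q/P).\tag{A.2}$$
*If $P^{1+\delta}\le q\le P^{2-\delta}$, then for $1\le K\le P$,*
$$\sum_{h\le K}n(h)\le C_\delta\,P\,(K/P)^{\delta/8}(\ln 2P)^{3/5}.\tag{A.3}$$

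*Proof.* If $n(h)\ge D$, then $k\le P/D$ and $\|hk\gamma\|\le1/(PD)$. Therefore
$$\#\{h\le P:n(h)\ge D\}\le\sum_{m\in\mathcal B_D}d(m),$$
where
$$\mathcal B_D=\Big\{1\le m\le \frac{P^2}{D}:\ \|m\gamma\|\le\frac1{PD}\Big\}.$$

Any $q$ consecutive integers contain at most $C(1+q/(PD))$ elements of $\mathcal B_D$. Also $\|m\gamma\|\ge1/(2q)$ for $1\le m<q$, so $\mathcal B_D$ is empty unless $D\le P^2/q+2q/P$. It follows that
$$D\,|\mathcal B_D|\le C(P/D+P^2/q+q/P).\tag{A.4}$$
Summing over dyadic $D\le P$ and using $d(m)\le C_\varepsilon m^\varepsilon$ proves (A.2).

For (A.3) we may assume that $P$ is large. By (A.4), the dyadic values $D>P^{\delta/4}$ contribute $O(P^{1-\delta/8})$.

Now let $D\le P^{\delta/4}$, and put $y=qP^{\delta/2}$. Cover $[1,P^2/D]$ by at most $2P^2/(Dy)$ intervals $(x-y,x]$, where $x$ is a multiple of $y$. Let $a/q$ be the convergent. On each interval, $m(\gamma-a/q)$ varies by at most $y/q^2\le1/(PD)$. So for $m\in\mathcal B_D$ in that interval, the residue $r$ of $ma$ modulo $q$ lies in a set of at most $5q/(PD)$ consecutive residues.

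Fix $r$ and put $e=(r,q)$. Write $m=em'$, and use $d(m)\le d(e)d(m')$. Shiu's estimate, with modulus $q/e$ and length $y/e$, bounds the contribution of this residue by $Cd(e)(y/q)\ln P$. Furthermore,
$$\sum_rd((r,q))\le\sum_{e\mid q}\Big(\frac{5q}{PDe}+1\Big)\le\frac{Cq}{PD}\ln\ln P,$$
since $q/(PD)\ge P^{3\delta/4}$. Altogether,
$$\sum_{m\in\mathcal B_D}d(m)\le CPD^{-2}(\ln P)^{6/5}.$$

Hence, for any $D_0\ge1$,
$$\sum_{h\le K}n(h)\le2KD_0+CP(\ln P)^{6/5}/D_0+CP^{1-\delta/8}.$$
The choice $D_0=(P/K)^{1/2}(\ln P)^{3/5}$ gives (A.3). ∎

Whenever (A.3) holds, (A.1) gives
$$\sum_{h\le K}|\Gamma_J(h)|^2\le C\sigma^4\bar m_J^2\min(1,K/P)^{\delta/8}(\ln N)^{3/5}.$$
Since $\sigma^2(\ln N)^{3/5}\le C\Sigma^{3/5}$, this implies (3.2) and (3.3). It remains to examine the two kinds of admissible pairs.

Suppose first that $\gamma$ has irrationality exponent less than 3. Then $q_{n+1}\le q_n^{2-4\delta}$ for some $\delta>0$ and all large $n$. For large $P$, the first denominator $q\ge P^{1+\delta}$ satisfies $q\le P^{2-\delta}$, so (A.3) applies. For bounded $P$, (A.3) is trivial.

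Suppose next that $q^{3/4}\le N<L\le q^{4/5}$. If $P\ge N'^{3/4}$, then $P^{5/4}\le q\le P^{16/9}$, and (A.3) applies with $\delta=1/5$.

If $P<N'^{3/4}$, we combine (A.2) with the trivial bound $\sum_hn(h)\le P^2$. Since $\min(P^2,q/P)\le q^{2/3}\le N'^{8/9}$, we get $\sum_hn(h)\le CN'^{9/10}$. By (A.1),
$$\sum_{h\ge1}|\Gamma_J(h)|^2\le Cm_JN'^{-1/10}.$$
As $\bar m_J\ge c/N'$, this implies (3.2) and (3.3) with $\eta=1/20$. Lemma 3.2 is proved. ∎

## References

1. Ao, P.: Absence of localization in energy space of a Bloch electron driven by a constant electric force, Phys. Rev. B **41**, 3998–4001 (1990).
2. Buslaev, V.S.: Kronig–Penney electron in a homogeneous electric field, Amer. Math. Soc. Transl. Ser. 2, **189** (1999).
3. Christ, M., Kiselev, A.: Maximal functions associated to filtrations, J. Funct. Anal. **179**, 409–425 (2001).
4. Christ, M., Kiselev, A.: Absolutely continuous spectrum of Stark operators, Ark. Mat. **41**, 1–33 (2003).
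5. Combes, J.-M., Hislop, P.D.: Localization for some continuous, random Hamiltonians in $d$ dimensions, J. Funct. Anal. **124**, 149–180 (1994).
6. Fiedler, H., Jurkat, W., Körner, O.: Asymptotic expansions of finite theta series, Acta Arith. **32**, 129–146 (1977).
7. Frank, R.L., Larson, S.: On the spectrum of the Kronig–Penney model in a constant electric field, Probab. Math. Phys. **3**, 431–490 (2022).
8. Gilbert, D.J.: On subordinacy and analysis of the spectrum of Schrödinger operators with two singular endpoints, Proc. Roy. Soc. Edinburgh **112A**, 213–229 (1989).
9. Gilbert, D.J., Pearson, D.B.: On subordinacy and analysis of the spectrum of one-dimensional Schrödinger operators, J. Math. Anal. Appl. **128**, 30–56 (1987).
10. Heath-Brown, D.R.: Pair correlation for fractional parts of $\alpha n^2$, Math. Proc. Cambridge Philos. Soc. **148**, 385–407 (2010).
11. Kiselev, A., Last, Y., Simon, B.: Modified Prüfer and EFGP transforms and the spectral analysis of one-dimensional Schrödinger operators, Comm. Math. Phys. **194**, 1–45 (1998).
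12. Last, Y., Simon, B.: Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schrödinger operators, Invent. Math. **135**, 329–367 (1999).
13. Lyons, T.: Differential equations driven by rough signals, Rev. Mat. Iberoamericana **14**, 215–310 (1998).
14. Perelman, G.: On the absolutely continuous spectrum of Stark operators, Comm. Math. Phys. **234**, 359–381 (2003).
15. Perelman, G.: Stark–Wannier type operators with purely singular spectrum, Asymptot. Anal. **44**, 1–45 (2005).
16. Pozharskii, A.A.: On the nature of the Stark–Wannier spectrum, St. Petersburg Math. J. **16**, 561–581 (2005).
17. Shiu, P.: A Brun–Titchmarsh theorem for multiplicative functions, J. Reine Angew. Math. **313**, 161–170 (1980).
18. Simon, B.: Operators with singular continuous spectrum: I. General operators, Ann. of Math. **141**, 131–145 (1995).
19. Teschl, G.: *Mathematical Methods in Quantum Mechanics*, 2nd ed., Amer. Math. Soc., Providence, 2014.
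20. Zygmund, A.: *Trigonometric Series*, 3rd ed., Cambridge University Press, 2002.
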